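\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{prob}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathbf C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{The Worst Case of the $k$-Means Method is $n^{\Theta(kd)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$k$-means, Lloyd's algorithm, Voronoi partitions, lower bounds, union of subspaces}

\begin{abstract}
Given $n$ points in $\R^d$, the $k$-means method stops within $n^{O(kd)}$ iterations because it never visits a partition twice. We prove that this counting bound is attained, up to the constant in the exponent, for all $k\ge2$ and $d\ge2$, as soon as $n$ exceeds a constant multiple of $(kd)^2$. For fixed $k$ and $d$, the earlier lower bounds were linear in $n$. With two clusters we obtain $\Omega(n^{d-1})$ iterations in fixed dimension, where $O(n^d)$ is an upper bound, and $2^{\Omega(n)}$ iterations when the dimension is unrestricted. The examples need no weights, ties or empty clusters. We also derive lower bounds for $k$-means++ seeding and for the alternating search for an optimal union of subspaces.
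\end{abstract}

\maketitle

\section{Introduction}

A standard way to model a data set $\F=\{f_1,\dots,f_n\}\subset\R^d$ is to look for centers $\CC=(c_1,\dots,c_k)$ with small error
\begin{equation}\label{error}
E(\F,\CC)=\sum_{f\in\F}\min_{1\le i\le k}\|f-c_i\|^2 .
\end{equation}
In practice this is done by the $k$-means method, also called Lloyd's algorithm \cite{Llo82}. One iteration assigns each point to its nearest center and then moves each center to the centroid of its points. The method stops when the partition of the data no longer changes.

Since the error decreases, no partition occurs twice. Inaba, Katoh and Imai \cite{IKI00} counted the partitions that $k$ centers can induce. Their count bounds the number of iterations by $O(n^{kd})$ for fixed $k$ and $d$, and by $n^{O(kd)}$ in general. This argument uses almost nothing about the method, and the observed number of iterations is far smaller. Dasgupta \cite{Das03} posed the problem of finding the true worst case.

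The first lower bounds, due to Dasgupta and to Har-Peled and Sadri \cite{HS05}, are of order $n$ and hold on the line. Arthur and Vassilvitskii \cite{AV06} then obtained $2^{\Omega(\sqrt n)}$ iterations in high dimension, and Vattani \cite{Vat11} obtained $2^{\Omega(n)}$ iterations in the plane. After a random perturbation of the data, on the other hand, the expected number of iterations is polynomial \cite{AMR11}. A survey of these results can be found in \cite{BLSS16}.

In both superpolynomial examples the number of clusters grows with $n$. In terms of $k$, Vattani's bound is $2^{\Omega(k)}$. It gains nothing from more points or more dimensions, and so it falls short of the upper bound by a factor $d\log n$ in the exponent. Vattani suggested that the upper bound might be close to the truth. To our knowledge, however, no superlinear lower bound was known for any fixed $k$ and $d$, and even a bound of the form $2^{O(k)}n$ had not been excluded.

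A related algorithm was proposed by Aldroubi, Cabrelli and Molter \cite{ACM08} for fitting a union of subspaces to data. They replace the non-linear error \eqref{error} by a function $\Gamma$ of two independent variables, a partition and a bundle of models, which can be minimized explicitly in each variable. The search then becomes a walk in a directed graph on the finite set of partitions. They use this to prove that optimal models exist and that the search terminates.

The $k$-means method is a walk of the same kind. In this paper we first prescribe a long path of partitions. The best bundle for each of them is given by a formula, and we choose the data so that the best partition for this bundle is the next one on the path. The outcome is that the worst case is $n^{\Theta(kd)}$ for all $k,d\ge2$ and $n\ge C(kd)^2$. For fixed $k$ and $d\ge5$ the exponent of $n$ lies between $\lfloor k/2\rfloor(d-4)$ and $kd$. For $k=2$ it lies between $d-1$ and $d$.

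The path that we prescribe is the orbit of a counter, and its design owes much to earlier work. A single register, in which each reassigned point causes the next reassignment, resembles the linear examples of \cite{Das03,HS05}. Restarting a small device by a much larger one is the principle of \cite{AV06,Vat11}. Long transients are also known for symmetric threshold networks \cite{GO81,HL88}. Two features are new here. Each register restarts its predecessor a number of times that is a power of $n$, and one pair of clusters carries almost $d$ registers without disturbing the neighboring pairs.

\subsection{Organization and Contribution}
Section \ref{abstract} formulates the question as Problem \ref{problem}, states the main theorem, and describes two counters without reference to geometry.

In Section \ref{two} we realize the first counter with two clusters, using one coordinate for each register.

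In Section \ref{high} we distribute this counter along a chain of $k$ clusters in dimension $d\ge5$. The main step is an exact cancellation of the effect of the large registers on the small ones. We also show that $k$-means++ seeding does not avoid these long runs.

In Section \ref{plane} we realize the second counter in the plane, which covers the dimensions $2$, $3$ and $4$.

Section \ref{subspaces} transfers the lower bounds to the search algorithm for unions of subspaces.

\section{The Abstract Setting}\label{abstract}

Let $\F$ be a finite family of points in $\R^d$, with repetitions allowed. Following \cite{ACM08}, we call a sequence $\CC=(c_1,\dots,c_k)$ of centers a \emph{bundle}. For a partition $P=(\F_1,\dots,\F_k)$ of $\F$ we put
\[
\Gamma(P,\CC)=\sum_{i=1}^k\sum_{f\in\F_i}\|f-c_i\|^2,
\]
so that $E(\F,\CC)=\min_P\Gamma(P,\CC)$. If no $\F_i$ is empty, the unique minimizer of $\Gamma(P,\cdot)$ is the bundle $\CC_P$ of centroids.

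\begin{definition}
Let $P$ and $P'=(\F_1',\dots,\F_k')$ be partitions into non-empty sets. We write $P\to P'$ if, for every $i$, each point of $\F_i'$ is strictly closer to the $i$-th center of $\CC_P$ than to any other. A \emph{run of length $N$} is a sequence
\[
P_1\to P_2\to\dots\to P_N\to P_N
\]
with $P_t\neq P_{t+1}$ for $t<N$. We denote by $T(n,k,d)$ the greatest length of a run with $k$ clusters on at most $n$ points of $\R^d$.
\end{definition}

Started from $\CC_{P_1}$, the $k$-means method follows the run, whatever its rules for ties and empty clusters. The quantity $\Gamma(P_t,\CC_{P_t})$ decreases strictly, so the partitions in a run are distinct.

\begin{remark}
A run is defined by finitely many strict inequalities that depend continuously on the data. It therefore survives a small perturbation, and repeated points can always be made distinct. Also, $T$ is non-decreasing in $n$ and $d$. Adding a distant point as a cluster of its own shows that
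\begin{equation}\label{odd}
T(n+1,k+1,d)\ge T(n,k,d).
\end{equation}
\end{remark}

\begin{prob}\label{problem}
Find the order of growth of $\log T(n,k,d)$. In particular, decide whether the exponent $kd$ of the counting bound is necessary.
\end{prob}

We recall the counting bound of \cite{IKI00} in an explicit form. By Warren's theorem \cite{War68}, $p$ real polynomials of degree at most two in $q\le p$ variables take at most $(22p/q)^q$ sign patterns without zeros. Every partition of a run after the first is determined by the signs of the polynomials $\|f-c_i\|^2-\|f-c_j\|^2$ at some bundle. By strictness, this bundle can be perturbed so that none of them vanishes. Taking $p=n\binom k2$ and $q=kd$ gives
\begin{equation}\label{upper}
T(n,k,d)\le 1+(11nk/d)^{kd}\qquad(k\ge2,\ n\ge 2d).
\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C_1$ such that, for $n\ge k\ge2$,
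\begin{enumerate}
\item $T(n,2,d)\ge\big\lfloor n/(8d)\big\rfloor^{d-1}$ for $d\ge2$;
\item $T(n,k,d)\ge\big\lfloor n/(16kd)\big\rfloor^{\lfloor k/2\rfloor(d-4)}$ for $d\ge5$;
\item $T(n,k,2)\ge\big\lfloor (n/(C_1k))^{1/3}\big\rfloor^{\lfloor k/2\rfloor}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{tight}
There is an absolute constant $C$ such that, for all $k\ge2$, $d\ge2$ and $n\ge C(kd)^2$,
\[
n^{kd/72}\le T(n,k,d)\le n^{2kd}.
\]
\end{corollary}

\begin{proof}
The upper bound follows from \eqref{upper}. If $d\ge5$ and $C$ is large, the base in part (2) is at least $n^{1/2}$ and the exponent is at least $kd/15$. If $d\le4$, the base in part (3) is at least $n^{1/6}$ and the exponent is at least $kd/12$.
\end{proof}

Thus the answer to Problem \ref{problem} in this range is $\log T(n,k,d)\asymp kd\log n$. The three parts of Theorem \ref{main} are proved in Sections \ref{two}, \ref{high} and \ref{plane}. The rest of this section contains what the proofs have in common.

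\subsection{Two Counters}
Fix integers $m,L\ge1$ and set $M=3m+1$. For an integer $t$ define
\[
g(t)=\begin{cases}0,&t\equiv0\pmod 3,\\ 1,&t\equiv1\pmod 3,\\ -1,&t\equiv2\pmod 3,\end{cases}
\qquad s_t=g(t)-g(t-1).
\]
Then $g(0)=0$, $g(M)=1$ and $s_t\in\{1,-2\}$, with $s_t=1$ when $t\equiv1\pmod 3$.

A \emph{register} holds a value $y\in\{0,\dots,M\}$. It receives a \emph{control} $\sigma\in\{-1,0,1\}$ and a \emph{signal} $\beta\in\{0,1\}$, and its next value is
\[
\Phi(y,\sigma,\beta)=
\begin{cases}
0,&\sigma=-1,\\
M,&\sigma=1,\\
y,&\sigma=0,\ 3\mid y,\ \beta=0,\\
\min\{y+1,M\},&\text{otherwise.}
\end{cases}
\]
Both counters have registers $y_1,\dots,y_L$. In both, the signal of register $1$ is always $1$ and the control of register $L$ is always $0$. All variables are updated simultaneously, and a prime denotes the next value.

In the \emph{direct counter}, the control of register $j<L$ is $g(y_{j+1})$. The signal of register $j>1$ is $1$ exactly when $y_{j-1}=M$.

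The \emph{relayed counter} has additional variables $x_1,\dots,x_{L-1}\in\{-1,0,1\}$, called relays. The control of register $j<L$ is $x_j$. The signal of register $j>1$ is $1$ exactly when $x_{j-1}=1$. The relays obey
\begin{equation}\label{relay}
x_j'=\begin{cases}
1,&g(y_{j+1})=0,\text{ and }x_j=1\text{ or }(x_j,y_j)=(0,M),\\
g(y_{j+1}),&\text{otherwise.}
\end{cases}
\end{equation}

The initial state has $y_L=0$, all other registers equal to $M$, and all relays equal to $1$. The \emph{orbit} of a counter is the sequence of states that starts there.

\begin{lemma}\label{counter}
The orbit of each counter reaches a fixed state, and it takes at least $m^L$ steps to do so. Along the orbit of the direct counter,
\begin{equation}\label{invariant}
g(y_j)\neq0\ \Longrightarrow\ y_{j-1}=M\qquad(2\le j\le L).
\end{equation}
\end{lemma}

\begin{proof}
Call a state \emph{full below $j$} if $y_i=M$ for all $i<j$ and, in the relayed counter, $x_i=1$ for all $i<j$. Since $g(M)=1$, we have:
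\begin{itemize}
\item[$(*)$] if a state is full below $j$ and $y_j=M$, then the next state is full below $j$.
\end{itemize}

We prove the following claim by induction on $j$. Suppose that a state is full below $j$, that $y_j=0$, and that the control of register $j$ remains $0$ as long as $y_j<M$. Then $y_j$ first reaches $M$ after a finite number $N_j\ge m^j$ of steps, and at that time the state is full below $j$. Moreover, in the direct counter, \eqref{invariant} holds during these steps for all indices up to $j$.

For $j=1$ the value increases at every step, so $N_1=M$. Let $j\ge2$, and consider a state that is full below $j$ with $y_j=3a$. The next state has $y_j=3a+1$ and is still full below $j$. If $a=m$, the register has reached $M$. Otherwise, in the direct counter the pair $(y_j,y_{j-1})$ passes through
\[
(3a+1,M),\quad(3a+2,M),\quad(3a+3,0).
\]
In the relayed counter the triple $(y_j,x_{j-1},y_{j-1})$ passes through
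\[
(3a+1,1,M),\quad(3a+2,1,M),\quad(3a+3,-1,M),\quad(3a+3,0,0).
\]
By $(*)$, the last of these states is full below $j-1$. From then on, as long as $y_{j-1}<M$, register $j$ stays at $3a+3$ and the control of register $j-1$ is $0$. So the inductive hypothesis applies. After $N_{j-1}$ steps, followed in the relayed counter by one step that sets $x_{j-1}=1$, the state is again full below $j$, now with $y_j=3(a+1)$.

This cycle occurs for $a=0,\dots,m-1$, whence $N_j\ge mN_{j-1}$. In the direct counter, the values $3a+1$ and $3a+2$ occur only together with $y_{j-1}=M$. This gives \eqref{invariant} for the index $j$. For smaller indices it follows from fullness or from the inductive hypothesis.

Finally, take $j=L$. The last state has all registers equal to $M$ and all relays equal to $1$, and this state is fixed.
\end{proof}

\subsection{A Register as a Family of Threshold Tests}
We will represent the value $y$ by $M$ switches, of which the first $y$ are on. For $|\gamma|\le1/4$ and $1\le t\le M$, define the thresholds
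\[
\theta_t(\gamma)=\begin{cases}t-1+\gamma,&t\equiv1\pmod3,\\ t-3/2,&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{threshold}
Let $y,\sigma,\beta$ be a value, a control and a signal. Let $K\ge2M$, $|\gamma|\le1/4$, $0<\mu\le1/4$ and $\rho_1,\dots,\rho_M\in[-1/4,1/4]$. If $3\mid y$, assume that $\rho_{y+1}-\gamma\ge\mu$ when $\beta=1$, and that $\rho_{y+1}-\gamma\le-\mu$ when $\beta=0$. Then
\[
y+K\sigma+\rho_t-\theta_t(\gamma)
\]
is at least $\mu$ for $t\le\Phi(y,\sigma,\beta)$, and at most $-\mu$ for $t>\Phi(y,\sigma,\beta)$.
\end{lemma}

\begin{proof}
We have $t-3/2\le\theta_t(\gamma)\le t-3/4$. Hence the expression is at least $M$ if $\sigma=1$, and at most $1-M$ if $\sigma=-1$.

Let $\sigma=0$. The expression is at least $1/2$ for $t\le y$ and at most $-1/4$ for $t\ge y+2$. For $t=y+1$ it is at least $1/4$ if $3\nmid y$, and it equals $\rho_{y+1}-\gamma$ if $3\mid y$.
\end{proof}

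In each of the next three sections we assign distinct partitions $P(z)$ to the states $z$ of one of the counters, and we verify that $P(z)\to P(z')$ along the orbit. By Lemma \ref{counter}, this produces a run of length greater than $m^L$.

\section{The Two-Cluster Case and Exponential Runs}\label{two}

\subsection{The Direct Counter in Terms of Inner Products}
Let $e_1,\dots,e_L$ be orthonormal, put $e_0=0$, and let $A=16M$. To switch $t$ of register $j$ we attach the vector
\begin{equation}\label{v}
v_{j,t}=A^je_j+4MA^{j-1}s_t\,e_{j-1}.
\end{equation}
For a state $y=(y_1,\dots,y_L)$ put $u_0=u_{L+1}=0$ and
\begin{equation}\label{u}
u_j=\sum_{t\le y_j}v_{j,t}=A^jy_j\,e_j+4MA^{j-1}g(y_j)\,e_{j-1}.
\end{equation}
The coefficients $\kappa_j$ in the next lemma will be needed in Section \ref{high}.

\begin{lemma}\label{vectors}
Let $\kappa_0,\dots,\kappa_L\in\{1/2,1\}$. There are numbers $\tau_{j,t}$, independent of the state, such that for every state $y$ of the direct counter the quantity
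\[
D_{j,t}=\ip{v_{j,t}}{\kappa_{j-1}u_{j-1}+u_j+\kappa_ju_{j+1}}-\tau_{j,t}
\]
is positive for $t\le y_j'$, is negative for $t>y_j'$, and satisfies $|D_{j,t}|\ge MA^{2j-2}$.
\end{lemma}

\begin{proof}
Let $\sigma_j$ be the control of register $j$. By \eqref{v} and \eqref{u}, the inner product equals $A^{2j}(y_j+4M\kappa_j\sigma_j+\rho_{j,t})$, where $\rho_{1,t}=0$ and
\[
\rho_{j,t}=\frac{s_t\big(\kappa_{j-1}y_{j-1}+4Mg(y_j)\big)}{64M}\qquad(j\ge2).
\]
In particular $|\rho_{j,t}|\le10/64$. Set $\tau_{j,t}=A^{2j}\theta_t(\gamma_j)$, where $\gamma_1=-1/4$ and $\gamma_j=\kappa_{j-1}(M-\frac12)/(64M)$ for $j\ge2$. If $j\ge2$, $3\mid y_j$ and $t=y_j+1$, then
\[
\rho_{j,t}-\gamma_j=\frac{\kappa_{j-1}(y_{j-1}-M+\frac12)}{64M}.
\]
This is positive exactly when $y_{j-1}=M$, and its absolute value is at least $\mu=1/(256M)$. For $j=1$ the difference is $1/4$. Lemma \ref{threshold} now applies with $K=4M\kappa_j$, and $\mu A^{2j}=MA^{2j-2}$.
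\end{proof}

\subsection{Centrally Symmetric Data}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $L=d-1$, take all $\kappa_j=1$, and complete $e_1,\dots,e_L$ to an orthonormal basis of $\R^d$ by a vector $\nu$. For a large number $H$ define
\[
f_{j,t}=v_{j,t}-\frac{\tau_{j,t}}{H}\,\nu,\qquad f_0=2H\nu+\sum_{j,t}f_{j,t}.
\]
The data are the points $\pm f_0$ and $\pm f_{j,t}$. Their number is $2LM+2\le8dm$. To a state $y$ we assign $P(y)=(\F_+,-\F_+)$, where
\[
\F_+=\{f_0\}\cup\{f_{j,t}:t\le y_j\}\cup\{-f_{j,t}:t>y_j\}.
\]
The points of $\F_+$ add up to $2S$, where $S=H\nu+\sum_j\sum_{t\le y_j}f_{j,t}$. The two centroids are opposite, so a point $f$ is strictly closer to the first one exactly when $\ip fS>0$.

Since $v_{j,t}$ is orthogonal to $u_i$ for $|i-j|\ge2$, we have, as $H\to\infty$,
\[
\ip{f_{j,t}}S=D_{j,t}+O(H^{-2}),\qquad \ip{f_0}S=2H^2+O(1).
\]
There are finitely many states. For large $H$, Lemma \ref{vectors} therefore gives $P(y)\to P(y')$ for all of them. Hence $T(8dm,2,d)\ge m^{d-1}$ for every $m\ge1$.
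\end{proof}

\begin{remark}
Hyperplanes split $n$ points of $\R^d$ in at most $2\sum_{i\le d}\binom{n-1}i$ ways \cite{Cov65}. So for fixed $d$ the worst case with two clusters lies between $\Omega(n^{d-1})$ and $O(n^d)$. Taking instead $d=\lfloor n/16\rfloor$, we obtain runs of length at least $2^{\lfloor n/16\rfloor-1}$. As there are at most $2^n$ partitions, the worst case with two clusters in unrestricted dimension is $2^{\Theta(n)}$.
\end{remark}

\section{The Higher Dimensional Case and Random Seeding}\label{high}

We now arrange $k$ clusters in a chain and place a block of registers between each two consecutive ones. A switch is again a pair of points that exchange clusters. The cluster sizes then never change, and the centroids depend linearly on the switches.

The difficulty is that a block also moves the bisectors next to it. Since the scales of the registers grow geometrically, this motion would put both points of a small switch on the same side. We cancel it by a slight tilt of each switch, which is possible because of \eqref{invariant}.

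\subsection{The Data}
Let $k$ be even and $d\ge5$. Split $\{1,\dots,L\}$ into consecutive blocks $J_1,\dots,J_{k-1}$, with $|J_i|=d-4$ for odd $i$ and $|J_i|=1$ for even $i$. This determines $L$, and $L\ge\frac k2(d-4)$. Put $\kappa_j=1$ if $j$ and $j+1$ lie in the same block, and $\kappa_j=1/2$ otherwise. Let $\tau_{j,t}$ and $D_{j,t}$ be as in Lemma \ref{vectors}.

Write $\R^d=\R^2\oplus\R^{d-2}$. Let $\nu_i$, $i\in\mathbb Z$, alternate between the two standard basis vectors of $\R^2$. Let $e_1,e_2,\dots$ run periodically through an orthonormal basis of $\R^{d-2}$, keep $e_0=0$, and define $v_{j,t}$ and $u_j$ by \eqref{v} and \eqref{u}.

Two adjacent blocks contain $d-3$ registers, and these involve at most $d-2$ consecutive vectors $e_j$. Hence inner products between vectors from the same block, or from adjacent blocks, are the same as in Section \ref{two}. Set
\[
U_i=\sum_{j\in J_i}u_j,
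\]
with $U_i=0$ for $i\notin\{1,\dots,k-1\}$. Then
\begin{equation}\label{field}
\ip{v_{j,t}}{U_{i-1}+2U_i+U_{i+1}}-2\tau_{j,t}=2D_{j,t}\qquad(j\in J_i).
\end{equation}

\begin{lemma}\label{cancel}
There are numbers $\lambda_{j,t}$, independent of the state, such that along the orbit of the direct counter
\[
\Lambda_i:=\sum_{j\in J_i}\sum_{t\le y_j}\lambda_{j,t}=\|U_i\|^2+2\ip{U_i}{U_{i-1}}\qquad(1\le i\le k-1).
\]
Moreover, $|\ip{U_{i'}}{U_{i'-1}}|\le4M^2A^{2j-2}$ whenever $j\in J_i$ and $i'\le i$.
\end{lemma}

\begin{proof}
The right-hand side equals $\sum_{j\in J_i}\big(\|u_j\|^2+2\ip{u_j}{u_{j-1}}\big)$. For $j\ge2$, \eqref{u} and \eqref{invariant} give
\begin{equation}\label{cross}
\ip{u_j}{u_{j-1}}=4MA^{2j-2}g(y_j)\,y_{j-1}=4M^2A^{2j-2}g(y_j).
\end{equation}
So the $j$-th summand depends on $y_j$ alone. It equals $q_j(y_j)$, where $q_1(t)=A^2t^2$ and
\[
q_j(t)=A^{2j}t^2+8M^2A^{2j-2}\big(2g(t)^2+g(t)\big)\qquad(j\ge2).
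\]
Since $q_j(0)=0$, we can take $\lambda_{j,t}=q_j(t)-q_j(t-1)$.

For the last assertion, $\ip{U_{i'}}{U_{i'-1}}$ vanishes if $i'\le1$. Otherwise it equals $\ip{u_{j_0}}{u_{j_0-1}}$ with $j_0=\min J_{i'}\le j$, and \eqref{cross} applies.
\end{proof}

Fix an integer $W\ge4dM$ and let $H$ be large. In this section $O(\cdot)$ and $o(\cdot)$ refer to $H\to\infty$, with all other parameters fixed. The clusters are numbered $0,\dots,k-1$. Their centers will lie near the vertices of the staircase
\[
a_0=0,\qquad a_i=a_{i-1}+H\nu_i ,
\]
whose edges have midpoints $b_i=(a_{i-1}+a_i)/2$. For $j\in J_i$ and $1\le t\le M$, define
\[
w_{j,t}=(-1)^iv_{j,t}+\frac{\lambda_{j,t}\,\nu_{i-1}-2\tau_{j,t}\,\nu_i}{H},
\qquad f^{\pm}_{j,t}=b_i\pm\frac W2\,w_{j,t}.
\]
We call the points $f^\pm_{j,t}$ \emph{mobile}. In the partition $P(y)$, if $t\le y_j$, then $f^+_{j,t}$ belongs to cluster $i$ and $f^-_{j,t}$ to cluster $i-1$. If $t>y_j$, the two are exchanged. The number of mobile points in a cluster does not depend on $y$ and is at most $(d-3)M$. Put
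\begin{equation}\label{centers}
Z_i=\sum_{j\in J_i}\sum_{t\le y_j}w_{j,t},\qquad Z_0=Z_k=0,\qquad c_i(y)=a_i+Z_i-Z_{i+1}.
\end{equation}

Let $y^0$ be the initial state. We complete cluster $i$ to exactly $W$ points by adding points that belong to it in every $P(y)$. Of these, $3dM$ are copies of a point $p_i$. The others are copies of $c_i(y^0)$ and are called \emph{seeds}. The point $p_i$ is chosen so that cluster $i$ of $P(y^0)$ has centroid $c_i(y^0)$. The mobile points of the cluster are at distance $H/2+O(1)$ from $a_i$, so
\begin{equation}\label{balance}
\|p_i-a_i\|\le H/6+O(1).
\end{equation}
Turning on the switch $(j,t)$, $j\in J_i$, moves the centroid of cluster $i$ by $w_{j,t}$ and that of cluster $i-1$ by $-w_{j,t}$. Therefore the best bundle for $P(y)$ is exactly $(c_0(y),\dots,c_{k-1}(y))$.

\subsection{The Best Partitions}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $y$ lie on the orbit and write $c_i=c_i(y)$. We show that $P(y)\to P(y')$ when $H$ is large.

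We have $c_i=a_i+O(1)$, and distinct vertices $a_i$ are at distance at least $H$. By \eqref{balance}, the seeds of cluster $i$ and the point $p_i$ are strictly closest to $c_i$.

Now let $j\in J_i$, so that $f^\pm_{j,t}=b_i+O(1)$. The midpoint $b_i$ is at distance $H/2$ from $a_{i-1}$ and $a_i$, and at distance at least $H$ from the other vertices. Thus only $c_{i-1}$ and $c_i$ compete for $f^\pm_{j,t}$. The center $c_i$ is strictly closer if
\[
\Delta^\pm=\Big\langle f^\pm_{j,t}-\frac{c_{i-1}+c_i}2,\ c_i-c_{i-1}\Big\rangle
\]
is positive, and $c_{i-1}$ is strictly closer if it is negative. By \eqref{centers},
\begin{align*}
f^\pm_{j,t}-\frac{c_{i-1}+c_i}2&=\pm\frac W2\,w_{j,t}+\frac{Z_{i+1}-Z_{i-1}}2,\\
c_i-c_{i-1}&=H\nu_i+(-1)^i(U_{i-1}+2U_i+U_{i+1})+O(1/H).
\end{align*}
Since $\nu_{i-1}\perp\nu_i$, equation \eqref{field} gives
\[
\ip{w_{j,t}}{c_i-c_{i-1}}=2D_{j,t}+o(1).
\]
Put $\Lambda_0=\Lambda_k=0$, so that the identity of Lemma \ref{cancel} also holds for these two indices. Because $\nu_{i-2}=\nu_i$, we have $\ip{Z_{i\pm1}}{H\nu_i}=\Lambda_{i\pm1}$. Hence
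\begin{align*}
&\ip{Z_{i+1}-Z_{i-1}}{c_i-c_{i-1}}\\
&\quad=\Lambda_{i+1}-\Lambda_{i-1}-\ip{U_{i+1}-U_{i-1}}{U_{i-1}+2U_i+U_{i+1}}+o(1)\\
&\quad=\big(\Lambda_{i+1}-\|U_{i+1}\|^2-2\ip{U_{i+1}}{U_i}\big)\\
&\qquad\qquad-\big(\Lambda_{i-1}-\|U_{i-1}\|^2\big)+2\ip{U_i}{U_{i-1}}+o(1).
\end{align*}
By Lemma \ref{cancel}, the first bracket vanishes and the second equals $2\ip{U_{i-1}}{U_{i-2}}$. We conclude that
\[
\Delta^\pm=\pm WD_{j,t}+\ip{U_i}{U_{i-1}}-\ip{U_{i-1}}{U_{i-2}}+o(1).
\]
The two inner products contribute at most $8M^2A^{2j-2}$ in absolute value, by Lemma \ref{cancel}. On the other hand, $W|D_{j,t}|\ge20M^2A^{2j-2}$ by Lemma \ref{vectors}. So for large $H$ the sign of $\Delta^\pm$ is that of $\pm D_{j,t}$. This proves $P(y)\to P(y')$.

With $W=4dM$ there are $4kdM\le16kdm$ points. Thus
\[
T(16kdm,k,d)\ge m^{\lfloor k/2\rfloor(d-4)}
\]
for even $k$ and every $m\ge1$. For odd $k$, use the construction for $k-1$ together with \eqref{odd}.
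\end{proof}

\begin{remark}
For $d\ge5$ and $n\ge32kd$, part (2) and \eqref{upper} place $\log T(n,k,d)$ between constant multiples of $kd\log\frac n{kd}$ and $kd\log\frac nd$. These have the same order whenever $k$ is bounded, or $n\ge k^{1+\varepsilon}d$ for a fixed $\varepsilon>0$.
\end{remark}

\subsection{Seeding by $k$-Means++}
The initial centers in this construction are data points, and they can even be made likely under the usual random choice. Recall that $k$-means++ \cite{AV07} draws the first center uniformly from the data. It draws each further center with probability proportional to the squared distance from the centers already chosen.

\begin{corollary}
Let $k$ be even, $d\ge5$, $m\ge1$ and $0<\varepsilon<1$. There is a family of at most $132k^5dm/\varepsilon$ points in $\R^d$ on which the $k$-means method, seeded by $k$-means++, performs at least $m^{k(d-4)/2}$ iterations with probability at least $1-\varepsilon$.
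\end{corollary}

\begin{proof}
Take $W=\lceil32k^4dM/\varepsilon\rceil$. At most $4kdM$ points are not seeds, and each cluster has at least $W/2$ seeds. For large $H$ the data have diameter at most $kH$, and seeds of different clusters are at least $H/2$ apart.

Suppose that the centers drawn so far are seeds of distinct clusters, and that fewer than $k$ have been drawn. The seeds of these clusters now have probability zero. The next draw fails to be a seed with probability at most
\[
\frac{4kdM\,(kH)^2}{(W/2)(H/2)^2}\le\frac\varepsilon k .
\]
The first draw fails with probability at most $4dM/W\le\varepsilon/k$. So with probability at least $1-\varepsilon$ the initial bundle is $\CC_{P(y^0)}$, up to order, and the method follows the run.
\end{proof}

\section{The Planar Case}\label{plane}

In the plane we use the relayed counter and two clusters for each register. The centers again lie near the vertices of a staircase. Relay $j$ sits on an edge that is parallel to the edge of register $j$ and perpendicular to that of register $j+1$. To first order it then responds to $y_j$ and to $g(y_{j+1})$, but not to the size of $y_{j+1}$. The cluster sizes now vary, and we control the resulting error by making the clusters large.

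\subsection{The Data}
Let $k=2L$ and $W=C_0M^3$, where the integer $C_0$ is a large absolute constant. In this section the constants implied by $O(\cdot)$ are absolute and do not depend on $C_0$.

Put $R_j=(128M)^j$, and let $\nu_j$ alternate between the standard basis vectors of $\R^2$. Define vertices $a_0,\dots,a_{2L-1}$ by
\[
a_0=0,\qquad a_{2j-1}=a_{2j-2}+2R_j\nu_j,\qquad a_{2j}=a_{2j-1}+2R_{j+1}\nu_j .
\]
Edge $r$ joins $a_{r-1}$ to $a_r$ and has midpoint $b_r$. Set $\ell_{2j-2}=\ell_{2j-1}=R_j$. Then $\ell_r$ is non-decreasing, and edge $r$ has length $2\ell_r$.

Register $j$ lies on edge $2j-1$. Its switch $t$, for $1\le t\le M$, consists of $32$ copies of
\[
f_{j,t}=b_{2j-1}+\frac{R_js_t}4\,\nu_{j-1}+\frac{32R_j\theta_t(\gamma_j)}W\,\nu_j ,
\]
where now $\gamma_1=-1/512$ and $\gamma_j=1/512$ for $j\ge2$. This switch is on if $t\le y_j$.

Relay $j<L$ lies on edge $2j$. It has two switches $t=0,1$, each consisting of the single point
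\[
h_{j,t}=b_{2j}+\frac{R_{j+1}\vartheta_t}{2W}\,\nu_j,\qquad\vartheta_0=-4,\quad\vartheta_1=\frac{M-\frac12}{4M}.
\]
This switch is on if $t\le x_j$.

In the partition $P(y,x)$, a mobile point of edge $r$ belongs to cluster $r-1$ if its switch is on, and to cluster $r$ otherwise. We add to cluster $r$ copies of a point $p_r$, which belong to it in every $P(y,x)$. Their number and position are chosen so that cluster $r$ of $P(0,0)$ has $W$ points and centroid $a_r$.

Only $O(M)$ mobile points can belong to cluster $r$, and their distances from $a_r$ add up to $O(M\ell_r)$. So this choice is possible, and
\begin{equation}\label{anchor}
\|p_r-a_r\|=O(M\ell_r/W).
\end{equation}

\begin{lemma}\label{linear}
Let $c_r=a_r+\delta_r$ be the centroid of cluster $r$ of $P(y,x)$. With the convention $x_0=x_L=0$,
\begin{align*}
W\delta_{2j-2}&=32R_jy_j\,\nu_j+R_j\big(8g(y_j)+x_{j-1}\big)\nu_{j-1}+O(M^2R_j/W),\\
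W\delta_{2j-1}&=\big(32R_jy_j+R_{j+1}x_j\big)\nu_j-8R_jg(y_j)\,\nu_{j-1}+O(M^2R_j/W).
\end{align*}
In particular, $\|\delta_r\|=O(M\ell_r/W)$.
\end{lemma}

\begin{proof}
Compare cluster $r\in\{2j-2,2j-1\}$ with the same cluster of $P(0,0)$. If $G$ and $G'$ are the families of points gained and lost, then
\[
\delta_r=\frac{\sum_{f\in G}(f-a_r)-\sum_{f\in G'}(f-a_r)}{W+|G|-|G'|}.
\]
Omit the terms with denominator $W$ from the definitions of the mobile points. The numerator then becomes exactly the stated main term, which is $O(MR_j)$. There are $O(M)$ omitted terms, each of size $O(MR_j/W)$. The denominator is $W+O(M)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{local}
If $C_0$ is large, then in every state $p_r$ is strictly closest to $c_r$, and every center nearest to a mobile point of edge $r$ is $c_{r-1}$ or $c_r$.
\end{lemma}

\begin{proof}
Both coordinates of $a_r$ are non-decreasing in $r$. Thus $\|a_r-a_q\|\ge2\max\{\ell_r,\ell_q\}$ for $q\ne r$. The first assertion follows from this, \eqref{anchor} and Lemma \ref{linear}.

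Let $f$ be a mobile point of edge $r$, and let $f^\circ$ be $f$ without its term with denominator $W$. Then $\|f-f^\circ\|=O(M\ell_{r-1}/W)$. We claim that
\begin{align*}
\|f^\circ-a_q\|&\ge\|f^\circ-a_{r-1}\|+\ell_{r-1}/2&&(q<r-1),\\
\|f^\circ-a_q\|&\ge\|f^\circ-a_r\|+\ell_q&&(q>r).
\end{align*}
Note that $\|b_r-a_q\|\ge2\ell_q$ for $q>r$.

If $r=2j$, then $f^\circ=b_r$ is at distance $\ell_r$ from both ends of its edge. For $q<r-1$, the $\nu_j$-coordinate of $b_r-a_q$ is at least $\ell_r+2\ell_{r-1}$. Both inequalities follow.

If $r=2j-1$, then $\|f^\circ-b_r\|\le R_j/2$, and $f^\circ$ is within $\frac{\sqrt5}2R_j$ of both ends. For $q<r-1$, the coordinates of $f^\circ-a_q$ along $\nu_j$ and $\nu_{j-1}$ are at least $R_j$ and $\frac32R_j$. Its length is therefore at least $\frac{\sqrt{13}}2R_j$, which gives the first inequality. The second holds because $\ell_q\ge128MR_j$ for $q>r$.

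Replacing $f^\circ$ by $f$ and the vertices by the centroids changes the two inequalities by $O(M\ell_{r-1}/W)$ and $O(M\ell_q/W)$, respectively. For large $C_0$ this is less than the gaps.
\end{proof}

\subsection{The Best Partitions}

\begin{proof}[Proof of Theorem \ref{main}(3)]
By Lemma \ref{local}, it remains to find, for each mobile point $f$ of edge $r$, the sign of
\begin{align*}
\Delta(f)&=\tfrac12\big(\|f-c_r\|^2-\|f-c_{r-1}\|^2\big)\\
&=-\ip{f-b_r}{a_r-a_{r-1}}+\ip{f-a_{r-1}}{\delta_{r-1}}+\ip{a_r-f}{\delta_r}\\
&\qquad+\tfrac12\big(\|\delta_r\|^2-\|\delta_{r-1}\|^2\big).
\end{align*}
The switch of $f$ is on in the next partition if $\Delta(f)>0$, and off if $\Delta(f)<0$.

For register $j$ we have $r=2j-1$. Up to $O(MR_j/W)$, the vectors $f_{j,t}-a_{r-1}$ and $a_r-f_{j,t}$ are $R_j(\nu_j+\frac14s_t\nu_{j-1})$ and $R_j(\nu_j-\frac14s_t\nu_{j-1})$. Lemma \ref{linear} gives
\begin{equation}\label{regtest}
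\frac{W\Delta(f_{j,t})}{64R_j^2}=y_j+2Mx_j+\rho_t-\theta_t(\gamma_j)+O(M^2/W),
\end{equation}
where $\rho_t=s_t\big(16g(y_j)+x_{j-1}\big)/256$. We have $|\rho_t|\le34/256$.

If $3\mid y_j$ and $t=y_j+1$, then $\rho_t-\gamma_j=x_{j-1}/256-\gamma_j$. This is at least $1/512$ when the signal of register $j$ is $1$, and at most $-1/512$ otherwise. By Lemma \ref{threshold}, the main term of \eqref{regtest} is at least $1/512$ for $t\le y_j'$ and at most $-1/512$ for $t>y_j'$.

For relay $j$ we have $r=2j$. Both $h_{j,t}-a_{r-1}$ and $a_r-h_{j,t}$ equal $R_{j+1}\nu_j+O(R_{j+1}/W)$. Lemma \ref{linear}, applied to $\delta_{2j-1}$ and $\delta_{2j}$, gives
\begin{equation}\label{reltest}
\frac{W\Delta(h_{j,t})}{R_{j+1}^2}=8g(y_{j+1})+2x_j+\frac{y_j}{4M}-\vartheta_t+O(M^2/W).
\end{equation}
If $g(y_{j+1})=1$, the main term exceeds $1$ for both values of $t$. If $g(y_{j+1})=-1$, it is less than $-1$ for both.

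Suppose that $g(y_{j+1})=0$. For $t=0$ the main term is at least $2$. For $t=1$ it equals
\[
2x_j+\frac{y_j-M+\frac12}{4M},
\]
which is positive exactly when $x_j=1$ or $(x_j,y_j)=(0,M)$. Comparing with \eqref{relay}, we see that in all cases the main term of \eqref{reltest} is at least $1/(8M)$ for $t\le x_j'$ and at most $-1/(8M)$ for $t>x_j'$.

The errors in \eqref{regtest} and \eqref{reltest} are $O(1/(C_0M))$. For a sufficiently large absolute constant $C_0$ they do not affect the signs, so $P(y,x)\to P(y',x')$.

The number of points is $kW\le64C_0km^3$. With $C_1=64C_0$, and using \eqref{odd} for odd $k$, we get $T(C_1km^3,k,2)\ge m^{\lfloor k/2\rfloor}$ for every $m\ge1$.
\end{proof}

\section{Search Algorithm for Unions of Subspaces}\label{subspaces}

In the algorithm of \cite{ACM08} the centers are replaced by linear subspaces of bounded dimension. Consider subspaces of dimension at most one. By the Eckart--Young theorem \cite{EY36}, a best subspace for a cluster is spanned by a top eigenvector of its second moment matrix. Runs are defined as before, with the additional requirement that each best subspace be unique.

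\begin{corollary}
On at most $n$ vectors of $\R^{d+1}$, the search algorithm of \cite{ACM08} for $k$ subspaces of dimension at most one has a run of length $T(n,k,d)$. In particular, all the lower bounds of Theorem \ref{main} apply to it.
\end{corollary}

\begin{proof}
Take a longest run of the $k$-means method, and replace each data point $f$ by $(\varepsilon f,1)$ with $\varepsilon>0$ small. If a cluster had centroid $c$, its normalized second moment matrix is now $(\varepsilon c,1)(\varepsilon c,1)^t+O(\varepsilon^2)$. The top eigenvalue of this matrix is simple, with eigenvector $(\varepsilon c+O(\varepsilon^2),1)$. The distance from $(\varepsilon f,1)$ to the corresponding line is $\varepsilon\|f-c\|+O(\varepsilon^2)$. Hence, for small $\varepsilon$, the finitely many strict inequalities that define the run remain true.
\end{proof}

\section{Conclusions}

Theorem \ref{main} shows that, in dimension at least two, counting partitions gives the right order for the exponent in the worst case of the $k$-means method. Each cluster contributes to the exponent in proportion to the dimension. In particular, there is no bound of the form $\varphi(k,d)\,n^{o(kd)}$, whatever the function $\varphi$, and fixing the number of clusters does not make the method polynomial.

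Some finer questions are not settled here. The constant in the exponent is not determined. For large $k$ and $d$ our bounds differ by a factor close to two, and for two clusters the exponent may be anywhere between $d-1$ and $d$. When $n$ is comparable to $kd$, the bounds for $\log T(n,k,d)$ still differ by a factor of order $\log k$. Finally, all our constructions use a second coordinate, and they say nothing about data on the line.

\end{document}
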